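\documentclass[leqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathtools}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Syz}{Syz}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Mukai's inequality without a K3 surface]{Mukai's inequality (bounding global sections on a curve) \\ without a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a curve of genus $g$ which generates the Picard group of a K3 surface, wall-crossing shows that a semistable bundle of slope $\mu$ has at most about $\mu^2/4g$ sections per unit rank. We prove that this bound holds, up to an error $\varepsilon g$ and in all ranks, on every curve without correspondences of small degree. This includes every curve of large gonality whose Jacobian has endomorphism ring $\mathbb{Z}$. Curves on K3 surfaces show that the bound is asymptotically sharp at every slope.
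\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the maximal number of global sections of a semistable vector bundle on a smooth complex projective curve $C$. A \emph{correspondence} on $C$ is an irreducible curve in $C\times C$, different from the diagonal, which dominates both factors. Let $\nu(C)$ be the least degree of a correspondence over the first factor. Our main result extends to curves with $\nu(C)$ large the bound that underlies Mukai's program for K3 surfaces.

\begin{Thm}\label{main}
For every $\varepsilon>0$ there is an integer $N$ with the following property. Let $C$ be any curve with $\nu(C)>N$, and let $g$ be its genus. Then every semistable vector bundle $E$ on $C$, of any rank and of slope $0\le\mu\le 2g-2$, satisfies
\begin{equation}\label{bound}
\frac{h^0(C,E)}{\rk E}\ \le\ \frac{\mu^2}{4g}+\varepsilon g .
\end{equation}
\end{Thm}

If the Jacobian satisfies $\End(JC)=\mathbb{Z}$, then $\nu(C)+1$ is the gonality of $C$ (Lemma \ref{gonality}), so the hypothesis only asks that the gonality exceed a constant. Some hypothesis is needed: at slope $g-1$, hyperelliptic and trigonal curves have about $g/2$ and $g/3$ sections per unit rank, while \eqref{bound} allows about $g/4$. The parabola $\mu^2/4g$ cannot be lowered at any value of $\mu/g$ (Proposition \ref{sharp}).

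This parabola is familiar from K3 surfaces, where it expresses Mukai's inequality $v^2\ge-2$ for stable sheaves \cite{Mu}. Suppose $C$ generates the Picard group of a K3 surface $X$. Feyzbakhsh \cite{Fe1,Fe2} bounds the sections of bundles on $C$ by wall-crossing on $X$. She reconstructs $X$ from a Brill--Noether locus whose members satisfy $h^0(E)/\rk E=1+\mu^2/(4g-4)$. By the same method, Feyzbakhsh and Li \cite[Theorem 1.1]{FL} prove
\[
\frac{h^0(C,E)}{\rk E}<1+\frac{g\,\mu^2}{4(g-1)^2}+\frac1g
\]
for all semistable $E$ of slope $\mu\le g-1$ on such a curve. Theorem \ref{main} says that the leading term does not depend on the existence of $X$. Among curves with $\nu(C)$ large, sections of K3 surfaces are asymptotically the most special ones for Brill--Noether theory in arbitrary rank.

In place of a surface we use a general line bundle $L$ of degree slightly larger than $g$, and the kernel $M_L$ of its evaluation map. The exterior powers of $M_L$ produce all the tangent lines of the parabola. The hypothesis on $C$ is needed for the following vanishing theorem.

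\begin{Thm}\label{vanishing}
For every integer $j\ge0$ and every $\zeta>0$ there are integers $B$ and $N$ with the following property. Let $C$ be a curve of genus $g$ with $\nu(C)>N$, and let $b\ge B$. If $L$ is a general line bundle of degree $g+b-1$ and $D$ is a general effective divisor of any degree $\ge\zeta g$, then
\[
H^1\big(C,\ \Lambda^jM_L\otimes L(D)\big)=0 .
\]
\end{Thm}

Theorem \ref{vanishing} forces certain products of syzygies of a bundle and of its Serre dual to vanish. A Poincar\'e inequality on the exterior algebra (Proposition \ref{expansion}) turns this into a filtration of $E$, each of whose factors is bounded by one tangent line. Semistability of $E$ then gives Theorem \ref{main}.

\begin{Rem}
For curves which are not assumed to lie on a particular surface, the earlier bounds in all ranks known to us are Clifford's inequality $h^0(E)/\rk E\le 1+\mu/2$ \cite{BGN} and its piecewise linear refinements \cite{Re,Me}; see the survey \cite{Ne}. Upper bounds for $h^0(E)/\rk E$ are the input for the constructions of stability conditions on Calabi--Yau threefolds in \cite{Li,FKLR}, and on coherent systems in \cite{FN}. For line bundles, the parabola in \eqref{bound} is the threshold suggested by the conjectures of Eisenbud and Harris on curves of high genus \cite{Ha}.

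Theorem \ref{main} is an asymptotic statement, and gives no information for slopes $\mu=o(g)$. We do not know whether it is enough to exclude coverings $C\to C'$ of small degree, instead of all correspondences of small degree.
\end{Rem}

\section{Syzygy bundles on curves}

This section fixes notation and recalls some standard facts. References for syzygy bundles are \cite{Gr,La2}. We write $K$ for the canonical bundle of $C$.

We use three elementary bounds for a vector bundle $F$ on $C$.
\begin{itemize}
\item[(a)] If all subsheaves of $F$ have slope $\le 2g-2$, then $h^0(F)\le 2g\rk F$. Indeed, $F$ has no section vanishing at $2g-1$ points.
\item[(b)] If $F$ is globally generated, then $h^0(F)\le\deg F+\rk F$.
\item[(c)] If $F$ is a subsheaf of a direct sum of copies of $K$, then $h^0(F)\le g\rk F$. Indeed, $F$ embeds in $K^{\oplus\rk F}$.
\end{itemize}

For $b\ge1$ put $J_b\coloneqq\Pic^{g+b-1}(C)$. The special line bundles form a closed subset of $J_b$ of codimension at least two. Let $b\ge2$ and let $L\in J_b$ be general. Then $L$ is base point free and $V\coloneqq H^0(L)$ has dimension $b$. The \emph{syzygy bundle} $M=M_L\coloneqq\ker(V\otimes\cO_C\to L)$ has rank $n\coloneqq b-1$, and
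\begin{equation}\label{duality}
\Lambda^{n-j}M\cong\Lambda^jM^\vee\otimes L^{-1}.
\end{equation}
For $1\le p\le n$ there is an exact sequence
\begin{equation}\label{koszul}
0\to\Lambda^pM\to\Lambda^pV\otimes\cO_C\to Q_p\to0,\qquad Q_p\coloneqq\Lambda^{p-1}M\otimes L .
\end{equation}
The bundle $Q_p$ has slope $(g+n)(b-p)/n$. Thus, with $t=p/b$,
\begin{equation}\label{numerics}
\rk Q_p=t\binom bp,\qquad \mu(Q_p)-g+1\le -tg+\frac gn+b .
\end{equation}
If $b\ge3$ and $x\in C$ is general, projection from $x$ gives an exact sequence
\begin{equation}\label{projection}
0\to M_{L(-x)}\to M_L\to\cO_C(-x)\to0 .
\end{equation}

\begin{Lem}\label{gonality}
We have $\nu(C)\le\operatorname{gon}(C)-1$ for $g\ge1$, with equality if $\End(JC)=\mathbb{Z}$.
\end{Lem}

\begin{proof}
Given a map $C\to\mathbb{P}^1$ of degree $k\geq 2$, a non-diagonal component of $C\times_{\mathbb{P}^1}C$ is a correspondence of degree at most $k-1$. Conversely, let a correspondence send a general point $y$ to $x_1+\dots+x_e$. If it acts on $JC$ as an integer $w$, then $\sum_i x_i^*\omega=w\cdot y^*\omega$ for all $\omega\in H^0(K)$. Hence the distinct points $y,x_1,\dots,x_e$ impose dependent conditions on $|K|$, and they move in a pencil.
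\end{proof}

In particular, $g$ is large whenever $\nu(C)$ is large.

Finally we recall a fact from geometric invariant theory. For an endomorphism of a tensor product $\Lambda\otimes U$, we write $\Tr_\Lambda$ for its partial trace, which is an endomorphism of $U$.

\begin{Lem}\label{KN}
Let $\Lambda$ be a Hermitian vector space, $U\ne0$ a vector space and $S\subset\Lambda\otimes U$ a subspace. Suppose that
\[
\frac{\dim S\cap(\Lambda\otimes U')}{\dim U'}\le\frac{\dim S}{\dim U}\qquad\text{for all } 0\neq U'\subset U .
\]
Then for every $c<\dim S/\dim U$ there is a Hermitian metric on $U$ such that the orthogonal projector $\Pi_S$ onto $S$ satisfies $\Tr_\Lambda\Pi_S\ge c\cdot\mathrm{id}_U$.
\end{Lem}

\begin{proof}
The hypothesis is the Hilbert--Mumford criterion for $S$ to be an $\mathrm{SL}(U)$-semistable point of the Grassmannian \cite[Proposition 1.14]{Si}. By the Kempf--Ness theorem \cite{KN,Ki}, the moment map takes arbitrarily small values on the orbit of $S$. The moment map is the traceless part of $\Tr_\Lambda\Pi_S$, and moving in the orbit amounts to changing the metric on $U$.
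\end{proof}

\section{A Poincar\'e inequality on the exterior algebra}

In this section we show that a subspace of positive density in an exterior algebra, if it is closed under contraction, fills almost the whole algebra in somewhat lower degree after a bounded number of multiplications. This is a linear analogue of Margulis' threshold theorem for monotone families of sets \cite{Ma}. The estimate must not depend on the dimension of the coefficient space, which will be the rank of a vector bundle.

Let $W$ and $H$ be Hermitian vector spaces, with $\dim W=n$. Choose an orthonormal basis $e_1,\dots,e_n$ of $W$. Let $\psi_k$ be exterior multiplication by $e_k$ on $\Lambda W\otimes H$, and let $\iota_k$ be its adjoint, a contraction. Then $\sum_k\psi_k\iota_k=p$ in degree $p$, and $\sum_k\iota_k\psi_k=n-p+1$ in degree $p-1$.

\begin{Def}
A graded subspace $X=\bigoplus X_p\subset\Lambda W\otimes H$ is \emph{closed} if $\iota_kX\subset X$ for all $k$. If $\Pi_p$ is the orthogonal projector onto $X_p$, we put
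\[
\rho_p(X)\coloneqq\frac{\dim X_p}{\binom np\dim H},\qquad S_p(X)\coloneqq\binom np^{-1}\Tr_{\Lambda^pW}\Pi_p\ \in\End(H).
\]
\end{Def}

We write $\|\cdot\|$ for the Hilbert--Schmidt norm on $\End(\Lambda^pW\otimes H)$, normalised so that the identity has norm one. Put $E_{kl}\coloneqq\psi_k\iota_l$.

\begin{Lem}\label{monotone}
Let $X$ be closed and $1\le p\le n$. Then $S_p(X)\le S_{p-1}(X)$, and hence $\rho_p(X)\le\rho_{p-1}(X)$. Moreover
\[
\sum_{k,l}\big\|(1-\Pi_p)E_{kl}\Pi_p\big\|^2\le p(n-p+1)\big(\rho_{p-1}(X)-\rho_p(X)\big).
\]
\end{Lem}

\begin{proof}
The positive semidefinite operator $\sum_l\iota_l\Pi_p\psi_l$ is bounded by $n-p+1$ and has image in $X_{p-1}$. Therefore
\begin{equation}\label{shadow}
\sum_l\iota_l\Pi_p\psi_l\le(n-p+1)\,\Pi_{p-1}.
\end{equation}
Taking partial traces gives the first claim, because $p\binom np=(n-p+1)\binom n{p-1}$. By \eqref{shadow}, the sum in the second claim, before normalisation, is at most
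\[
(n-p+1)\sum_k\Tr\big((1-\Pi_p)\psi_k\Pi_{p-1}\iota_k\big).
\]
Since $\Pi_{p-1}\iota_k\Pi_p=\iota_k\Pi_p$, the last sum equals $(n-p+1)\dim X_{p-1}-p\dim X_p$. Dividing by $\binom np\dim H$ proves the claim.
\end{proof}

For $i\ge0$ put $X^i\coloneqq\sum_{j\le i}\Lambda^jW\wedge X$. If $X$ is closed, so is $X^i$.

\begin{Prop}\label{expansion}
Let $X$ be closed, and let $0\le p_0<p_1\le n$. Suppose that $S_{p_1}(X)\ge\lambda\cdot\mathrm{id}_H$ with $0<\lambda\le1$. Then for every $m\ge1$,
\[
1-\rho_{p_0}(X^m)\le\frac{4n}{\lambda\,m\,(p_1-p_0)} .
\]
\end{Prop}

\begin{proof}
\textbf{Step 1.} Fix $p_0<p\le p_1$. Let $\Pi^i$ be the orthogonal projector onto $X^i_p$ and put
\[
\Phi\coloneqq\frac1m\sum_{i=0}^{m-1}\Pi^i .
\]
The flag $X^0_p\subset\dots\subset X^{m-1}_p$ splits $\Lambda^pW\otimes H$ into orthogonal layers numbered $0,\dots,m$. On the $i$-th layer, $\Phi$ is the scalar $1-i/m$. Both $E_{kl}$ and its adjoint $E_{lk}$ map $X^i_p$ into $X^{i+1}_p$. So $E_{kl}$ is block tridiagonal, and its block from layer $i$ to layer $i+1$ is $(1-\Pi^i)E_{kl}\Pi^i$. Lemma \ref{monotone} gives
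\begin{equation}\label{energy}
\sum_{k,l}\big\|[E_{kl},\Phi]\big\|^2=\frac2{m^2}\sum_{i=0}^{m-1}\sum_{k,l}\big\|(1-\Pi^i)E_{kl}\Pi^i\big\|^2
\le\frac{2n^2}{m^2}\sum_{i=0}^{m-1}\big(\rho_{p-1}(X^i)-\rho_p(X^i)\big).
\end{equation}

\textbf{Step 2.} The $E_{kl}$ give the action of $\mathfrak{gl}(W)$, and the left side of \eqref{energy} is the quadratic form of the Casimir operator. The module $\End(\Lambda^pW)$ is the sum of the irreducible modules with highest weights $(1^a,0^{n-2a},(-1)^a)$ for $0\le a\le\min(p,n-p)$. The Casimir operator acts on these by $2a(n+1-a)$, which is at least $2n$ for $a\ne0$. Let $1\otimes S$ be the orthogonal projection of $\Phi$ to $1\otimes\End(H)$. We obtain
\[
\|\Phi-1\otimes S\|^2\le\frac n{m^2}\sum_{i=0}^{m-1}\big(\rho_{p-1}(X^i)-\rho_p(X^i)\big).
\]
The sum of the right side over $p_0<p\le p_1$ is at most $n/m$. Hence we can choose $p$ so that
\[
\|\Phi-1\otimes S\|^2\le\delta\coloneqq\frac n{m(p_1-p_0)} .
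\]

\textbf{Step 3.} We have $\Pi^0\Phi=\Pi^0$, and $S_p(X)\ge\lambda$ by Lemma \ref{monotone}. Therefore
\[
\lambda\,\|1-1\otimes S\|^2\le\|\Pi^0(1-1\otimes S)\|^2=\|\Pi^0(\Phi-1\otimes S)\|^2\le\delta .
\]
The projector $\Pi'\coloneqq1-\Pi^{m-1}$ satisfies $\Pi'\Phi=0$, so
\[
\|\Pi'\|\le\|\Pi'(1\otimes S-\Phi)\|+\|1-1\otimes S\|\le\sqrt\delta+\sqrt{\delta/\lambda}.
\]
Thus $1-\rho_p(X^{m-1})=\|\Pi'\|^2\le4\delta/\lambda$. The claim follows since $\rho_{p_0}(X^m)\ge\rho_p(X^{m-1})$.
\end{proof}

\section{Syzygies of a general line bundle}

This section contains the proof of Theorem \ref{vanishing}. We compare $L$ with its projections $L(-x)$, as is usual in the study of syzygies \cite{Ap,La2}. We first show that a space of alternating forms on $H^0(L)$ of bounded dimension, if it is compatible with many successive projections, depends only on the values of sections along a fixed divisor. A failure of Theorem \ref{vanishing} gives such a space for a general point $y\in C$. The divisor then traces out a correspondence as $y$ varies.

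\subsection{Towers of forms}
In this subsection $C$ is defined over any algebraically closed field of characteristic zero. Fix a point $o\in C$, and normalise the Poincar\'e bundles to be trivial along $o$. Let $\cP_b$ be the Picard bundle on the non-special locus of $J_b$, with fibres $H^0(L)$. Let $j\ge1$. A \emph{family of $j$-forms} on $J_b$ is a saturated subsheaf $\cY_b\subset\Lambda^j\cP_b^\vee$. It is determined by its fibres $Y_b(L)\subset\Lambda^jH^0(L)^*$ at general $L$.

\begin{Def}
A \emph{tower} of $j$-forms on $[b_0,b_1]$ consists of families $\cY_b$ for $b_0\le b\le b_1$ such that, for $b>b_0$ and general $(L,x)\in J_b\times C$, restriction of forms maps $Y_b(L)$ onto $Y_{b-1}(L(-x))$. Its \emph{rank} is the rank of $\cY_{b_1}$.
\end{Def}

The ranks of the families in a tower do not increase as $b$ decreases.

\begin{Lem}\label{point}
Let $b\ge3$, and let $\cY_{b-2},\cY_{b-1},\cY_b$ be a tower whose three families have the same rank $\rho\ge1$. Then there is a point $x_0\in C$ such that, for general $L\in J_b$, some non-zero form in $Y_b(L)$ restricts to zero on $H^0(L(-x_0))$.
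\end{Lem}

\begin{proof}
For general $L\in J_b$, let $Z_b(L)$ be the set of points $x\in C$ such that $Y_b(L)\to\Lambda^jH^0(L(-x))^*$ is not injective. Define $Z_{b-1}$ in the same way. Both sets are finite, since the ranks agree.

\textbf{Step 1.} We show that $Z_b(L)$ does not depend on $L$. For general $(L,x')$, restriction is injective on $Y_b(L)$, so $Z_b(L)\subset Z_{b-1}(L(-x'))$. Thus for general $L'\in J_{b-1}$, the sets $Z_b(L'(x'))$ lie in the fixed finite set $Z_{b-1}(L')$. They are therefore independent of the general point $x'$. So the rational map $L\mapsto Z_b(L)$ is invariant under translation by $x'-x''$, for general $x'$ and $x''$. These translations generate the Jacobian, hence the map is constant.

\textbf{Step 2.} It remains to show that $Z_b(L)$ is not empty. On $J_b\times C$ consider the maps $\pi(L,x)=L$ and $\sigma(L,x)=L(-x)$, and let $\cO(o)$ be pulled back from $C$. Outside a subset of codimension two, the inclusions $H^0(L(-x))\subset H^0(L)$ form a map $\sigma^*\cP_{b-1}\otimes\cO(-o)\to\pi^*\cP_b$. Restriction of forms is then a generically bijective map $\pi^*\cY_b\to\sigma^*\cY_{b-1}\otimes\cO(jo)$. Extend the determinants of $\cY_b$ and $\cY_{b-1}$ to line bundles $\mathcal{D}_b$ on $J_b$ and $\mathcal{D}_{b-1}$ on $J_{b-1}$. We obtain a non-zero section of
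\[
\mathcal{N}\coloneqq\sigma^*\mathcal{D}_{b-1}\otimes\pi^*\mathcal{D}_b^{-1}\otimes\cO(j\rho\,o).
\]
For general $L$, the curve $\{L\}\times C$ avoids the locus of codimension two where $\sigma^*\cY_{b-1}$ is undefined or is not a subbundle. On this curve the section vanishes exactly at $Z_b(L)$.

Suppose $Z_b(L)$ is empty. Then the divisor of the section is pulled back from $J_b$, and so is $\mathcal{N}$. Restricting to the fibres $J_b\times\{x\}$ shows that $\mathcal{D}_{b-1}$ is invariant under translation by all differences $x-x'$. Hence it is numerically trivial. But then $\mathcal{N}$ has degree $j\rho>0$ on $\{L\}\times C$, a contradiction.
\end{proof}

\begin{Lem}\label{weak}
Take a tower of rank at most $\rho$ on $[b_0,b_1]$, where $b_0>\rho$ and $b_1-b_0\ge2\rho$. There is an effective divisor $Z$ of degree at most $\rho$ such that all forms in $Y_b(L)$ restrict to zero on $H^0(L(-Z))$, for $b_0\le b\le b_1-2\rho$ and general $L\in J_b$.
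\end{Lem}

\begin{proof}
We use induction on $\rho$, the case $\rho=0$ being trivial. If $\cY_{b_1-2}$ has rank less than $\rho$, discard the two top families. Otherwise Lemma \ref{point}, applied to the three top families, gives a point $x_0$. The restrictions of the spaces $Y_b(L)$ to $H^0(L(-x_0))$ form a tower on $[b_0-1,b_1-1]$ of rank less than $\rho$. Add $x_0$ to the divisor given by the induction hypothesis for this tower.
\end{proof}

\begin{Prop}\label{local}
There is an integer $T=T(j,\rho)$, independent of the curve, with the following property. Take a tower of $j$-forms of rank at most $\rho$ on $[b_0,b_0+T]$, where $b_0\ge T$. Then there is an effective divisor $Z$ of degree at most $T$ such that, for general $L\in J_{b_0}$, every form in $Y_{b_0}(L)$ vanishes as soon as one of its arguments lies in $H^0(L(-Z))$.
\end{Prop}

\begin{proof}
We prove the following by descending induction on $i=j,\dots,1$. After discarding a bounded number of families at the top, there is a divisor $Z_i$ of bounded degree such that all forms in the tower vanish whenever at least $i$ arguments lie in $H^0(L(-Z_i))$. Here bounded means bounded in terms of $j$ and $\rho$. The case $i=j$ is Lemma \ref{weak}.

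Suppose $Z=Z_{i+1}$ has been found. For $\theta\in Y_b(L)$ and $s_1,\dots,s_{j-i}\in H^0(L)$, consider the $i$-form $\theta(s_1,\dots,s_{j-i},-)$ on $H^0(L(-Z))$. It depends on the $s_k$ only through their images in $H^0(L|_Z)$. So these $i$-forms span a space of dimension at most $\rho(\deg Z)^j$. If $b>\deg Z$ and $(L,x)$ is general, then $H^0(L(-x))\to H^0(L|_Z)$ is surjective, so we may take all $s_k$ in $H^0(L(-x))$. It follows that these spaces, indexed by $L(-Z)$, form a tower of $i$-forms of bounded rank. Lemma \ref{weak} gives a divisor $Z'$ for this tower, and we put $Z_i=Z+Z'$.

There are $j$ steps, so a sufficiently large $T$ leaves room for all of them. Take $Z=Z_1$.
\end{proof}

\subsection{The vanishing theorem}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Put $F^j_L\coloneqq\Lambda^jM_L^\vee\otimes K\otimes L^{-1}$. By Serre duality we must show that $H^0(F^j_L(-D))=0$. We use induction on $j$. The case $j=0$ holds because $L$ is non-special. Let $j\ge1$, and suppose the theorem holds for $(j-1,\zeta/4)$ with $B=b_0\ge2$. A \emph{constant} will mean a number depending only on $j$ and $\zeta$. By Lemma \ref{gonality}, we may assume that $g$ exceeds any given constant.

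For general $L\in J_b$ and a general effective divisor $D$ of degree $z$, put
\[
f_b(z)\coloneqq h^0\big(F^j_L(-D)\big),\qquad r_b(z)\coloneqq f_b(z)-f_b(z+1).
\]
Let $Y(L,D)\subset F^j_L$ be the saturation of the subsheaf generated by $H^0(F^j_L(-D))$. It has rank $r_b(z)$. Since $Y(L,D+x')\subset Y(L,D)$, the function $r_b$ is non-increasing. If $r_b(z)=r_b(z+1)$, then $Y(L,D+x')=Y(L,D)$ does not depend on $x'$. By symmetry in the points of $D+x'$, it then does not depend on $D$ either.

\textbf{Step 1.} We bound the ranks $r_b(z)$ independently of $b$. For $b>b_0$, the sequence \eqref{projection} gives
\[
0\to F^{j-1}_{L(-x)}\to F^j_L\xrightarrow{\ \varphi\ }F^j_{L(-x)}(-x)\to0 .
\]
Put $h\coloneqq\lceil\zeta g/4\rceil$. If $\deg D=z\ge h$, the induction hypothesis shows that $\varphi$ embeds $H^0(F^j_L(-D))$ into $H^0(F^j_{L(-x)}(-D))$. For $b=b_0$, we apply the bound (b) of Section 2 to the globally generated bundle $\Lambda^jM_L^\vee\otimes K\supset F^j_L$. With $A\coloneqq2^{b_0+1}$ we get
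\begin{equation}\label{chain}
f_b(z)\le f_{b-1}(z)\le\dots\le f_{b_0}(z)\le Ag\qquad\text{for } z\ge h .
\end{equation}
As $f_b(h)\ge h\,r_b(2h)$, we have $r_b(z)\le\rho\coloneqq\lceil4A/\zeta\rceil$ for all $z\ge2h$ and $b\ge b_0$.

\textbf{Step 2.} We find a range in which the subbundles $Y(L,D)$ are compatible with projection. Let $T=T(j,\rho)$ be as in Proposition \ref{local}, and put
\[
R\coloneqq\rho(T+1)+1,\qquad w\coloneqq\lfloor h/R\rfloor,\qquad z_i\coloneqq2h+iw\quad(0\le i\le R).
\]
Call $b>b_0$ a \emph{jump} if $f_{b-1}(z_i)-f_b(z_i)\ge w$ for some $i<R$. By \eqref{chain}, there are at most $RAg/w\le8R^2A/\zeta$ jumps. Hence there are a constant $B$ and an integer $b_1$, with $b_0+2T+3\le b_1\le B$, such that $[b_1,b_1+T]$ contains no jump. Each of the $T+1$ functions $r_b$ with $b$ in this range drops at most $\rho$ times beyond $2h$. So all of them are constant on one of the $R$ intervals $[z_i,z_{i+1}]$. From now on let $\deg D=z_i$. For $b_1\le b\le b_1+T$, the subbundle $Y(L)\coloneqq Y(L,D)$ is independent of $D$.

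We claim that for $b_1<b\le b_1+T$ the map $\varphi\colon Y(L)\to Y(L(-x))$ is generically surjective. As $r_{b-1}$ is constant on $[z_i,z_i+w]$, the space $H^0(F^j_{L(-x)}(-D))$ surjects onto the sum of the fibres of $Y(L(-x))$ at $w$ further general points. If the claim failed, the image of $H^0(F^j_L(-D))$ in this space would have codimension at least $w$. Then $b$ would be a jump.

\textbf{Step 3.} Let $\Bbbk$ be an algebraic closure of $\mathbb{C}(C)$, and let $y\in C(\Bbbk)$ be the generic point. The fibre of $M_L$ at $y$ is $H^0(L(-y))$. So the fibre of $Y(L)$ at $y$ is a space of $j$-forms on $H^0(L(-y))$, and $\varphi$ is restriction of forms. By Step 2 these spaces, indexed by $L(-y)$, form a tower of rank at most $\rho$ on the curve $C_\Bbbk$. The tower is defined over $\mathbb{C}(C)$.

Let $Z$ be a divisor on $C_\Bbbk$ given by Proposition \ref{local}. If $Z'$ is another one, then for general $L'\in J_{b_1-1}$ we have
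\[
H^0(L'(-Z))+H^0(L'(-Z'))=H^0\big(L'(-\min(Z,Z'))\big),
\]
because $L'(-\max(Z,Z'))$ is non-special. So there is a smallest such $Z$, and it is Galois invariant. Its closure in $C\times C$ has degree at most $T$ over the first factor. We may assume $\nu(C)>T$. Then the closure of $y+Z$ has the form
\[
\mathcal{Z}=a\Delta+C\times Z_0,\qquad a\ge1,\quad a+\deg Z_0\le T+1,
\]
where $\Delta$ is the diagonal and $Z_0$ is an effective divisor on $C$.

\textbf{Step 4.} Let $L\in J_{b_1}$ be general, and let $\mathcal{Z}_y$ be the fibre of $\mathcal{Z}$ over a closed point $y\in C$. The curve $y\mapsto L(-\mathcal{Z}_y)$ avoids the locus of special line bundles, which has codimension at least two. So the map
\[
H^0(L)\otimes\cO_C\to pr_{1*}\big(pr_2^*L|_{\mathcal{Z}}\big)
\]
is surjective. Let $M'\subset M_L$ be its kernel. The bundle $M_L/M'$ has a filtration whose factors are $L\otimes K^k$ for $1\le k<a$, and $\cO_C(-ax)$ for the points $x$ of $Z_0$, counted with multiplicity. By Step 3,
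\[
Y(L)\subset\Lambda^j(M_L/M')^\vee\otimes K\otimes L^{-1}.
\]
The right side has a filtration by line bundles, each of which is a subsheaf of $K\otimes L^{-1}(aZ_0)$. This line bundle has at most $a\deg Z_0\le(T+1)^2$ independent sections, so none of its non-zero sections vanishes on the general divisor $D$. Therefore $f_{b_1}(z_i)=0$. Since $z_i\le3h\le\zeta g$, the inequalities \eqref{chain} give $f_b(z)=0$ for all $b\ge B$ and $z\ge\zeta g$.
\end{proof}

\section{The number of global sections}

We now prove Theorem \ref{main}. We first show that a bundle with many syzygies contains a subbundle whose twist by $Q_p$ is almost non-special. We then filter a semistable bundle by such subbundles. At the end we show that the resulting bound is sharp.

Fix an integer $q\ge2$ and put $m\coloneqq4q^4$. By Theorem \ref{vanishing}, \eqref{duality} and Serre duality, there are integers $N$ and $b>m$, depending only on $q$, with $q^2\mid b$ and with the following property. On any curve $C$ with $\nu(C)>N$ we have $g\ge qb$, and
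\begin{equation}\label{orthogonal}
H^0\big(\Lambda^{n-j}M\otimes K(-D)\big)=0\qquad\text{for } 0\le j\le m,
\end{equation}
where $L\in J_b$ is general and $D$ is a general effective divisor of degree $\lceil g/q\rceil$. We fix such $C$, $L$ and $D$, and keep the notation $V$, $M$, $n$, $Q_p$ of Section 2.

\subsection{Bundles with many syzygies}
We call a vector bundle $F$ \emph{$p$-positive} if
\[
h^1(Q_p\otimes F)\le\frac gq\,\rk(Q_p\otimes F).
\]
An extension of $p$-positive bundles is $p$-positive.

\begin{Prop}\label{dichotomy}
Let $1\le p<p'\le n$ with $p'-p\ge b/q^2$. If a vector bundle $G$ satisfies
\[
h^0\big(\Lambda^{p'}M\otimes G(-D)\big)>\frac1q\binom b{p'}\,h^0\big(G(-D)\big),
\]
then it has a non-zero $p$-positive subbundle.
\end{Prop}

\begin{proof}
For a subspace $U\subset H^0(G(-D))$ put
\[
\Syz_k(U)\coloneqq(\Lambda^kV\otimes U)\cap H^0\big(\Lambda^kM\otimes G(-D)\big).
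\]
Choose $U\ne0$ maximising $\dim\Syz_{p'}(U)/\dim U$, and fix a Hermitian metric on $V$. Lemma \ref{KN} gives a metric on $U$ such that the projector $\Pi$ onto $\Syz_{p'}(U)$ satisfies
\begin{equation}\label{balanced}
\Tr_{\Lambda^{p'}V}\Pi\ge\frac1q\binom b{p'}\ge\frac1q\binom n{p'} .
\end{equation}
Let $F\subset G$ be the subbundle which is generically generated by $U$. We show that $F$ is $p$-positive.

Take a general point $y\in C$. Put $W\coloneqq M_y\subset V$ and $H\coloneqq F_y$. Give $H$ the quotient metric under the evaluation map $e\colon U\to H$, so that $ee^*=\mathrm{id}_H$. The images $X_k\subset\Lambda^kW\otimes H$ of the spaces $\Syz_k(U)$ form a closed subspace $X$, because syzygies are preserved under contraction with $V^*$. The positive semidefinite operator $(1\otimes e)\Pi(1\otimes e)^*$ is bounded by one and has image in $X_{p'}$. Hence it is bounded by the projector onto $X_{p'}$, and \eqref{balanced} gives $S_{p'}(X)\ge1/q$. By Proposition \ref{expansion},
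\begin{equation}\label{dense}
1-\rho_{p-1}(X^m)\le\frac{4nq}{m(p'-p+1)}\le\frac1q .
\end{equation}

Let $\beta$ be a section of $\Lambda^{n-p+1}M\otimes K\otimes F^\vee$, and let $\alpha\in\Syz_{p-1-j}(U)$ with $0\le j\le m$. Exterior multiplication and the pairing of $F$ with $F^\vee$ turn $\alpha$ and $\beta$ into a section of $\Lambda^{n-j}M\otimes K(-D)$. It is zero by \eqref{orthogonal}. Therefore $\beta(y)$ annihilates $X^m_{p-1}$ under the perfect pairing between $\Lambda^{n-p+1}W\otimes H^*$ and $\Lambda^{p-1}W\otimes H$. By \eqref{dense}, the sections $\beta$ generate a subsheaf of rank at most $\frac1q\rk(Q_p\otimes F)$.

Since $M$ and $F^\vee$ are subsheaves of trivial bundles, this subsheaf embeds in a direct sum of copies of $K$. By Serre duality, \eqref{duality} and the bound (c) of Section 2,
\[
h^1(Q_p\otimes F)=h^0\big(\Lambda^{n-p+1}M\otimes K\otimes F^\vee\big)\le\frac gq\,\rk(Q_p\otimes F).\qedhere
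\]
\end{proof}

The next lemma treats bundles with few syzygies. Put $u(p)\coloneqq p/(b-p+1)$.

\begin{Lem}\label{few}
Let $1\le p\le p'\le n$. If a vector bundle $G$ satisfies $h^0(\Lambda^{p'}M\otimes G)\le\frac1q\binom b{p'}h^0(G)$, then
\[
\Big(1-\frac1q\Big)h^0(G)\le\frac{u(p')}{u(p)}\binom bp^{-1}h^0(Q_p\otimes G).
\]
\end{Lem}

\begin{proof}
Let $I_k$ be the image of the Koszul differential $\Lambda^kV\otimes H^0(G)\to\Lambda^{k-1}V\otimes H^0(L\otimes G)$. By \eqref{koszul}, the kernel of this map is $H^0(\Lambda^kM\otimes G)$, and $I_k\subset H^0(Q_k\otimes G)$. In particular $\dim I_{p'}\ge(1-\frac1q)\binom b{p'}h^0(G)$. Contractions anticommute with the differential, so $\bigoplus I_k$ is a closed subspace of $\Lambda V\otimes H^0(L\otimes G)$. By Lemma \ref{monotone}, the ratio $\dim I_k/\binom b{k-1}$ is non-increasing in $k$. The claim follows since $\binom b{k-1}=u(k)\binom bk$.
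\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be semistable of rank $r$ and slope $0\le\mu\le2g-2$. The constants implied by $O(\cdot)$ below are absolute. Put $s\coloneqq(q-1)^2$ and
\[
t_i\coloneqq\frac{q-1+i}{q^2},\qquad p_i\coloneqq t_ib\qquad(1\le i\le s+1),
\]
so that $t_1=1/q$ and $t_s=1-1/q$. It is convenient to set $t_0\coloneqq t_1$ and $p_0\coloneqq p_1$.

\textbf{Step 1.} We define a filtration by subbundles
\[
0=E_{s+1}\subset E_s\subset\dots\subset E_1\subset E_0=E .
\]
For $i=s,\dots,1$, let $E_i\supset E_{i+1}$ be a maximal subbundle such that $E_i/E_{i+1}$ is $p_i$-positive. We allow $E_i=E_{i+1}$. Put $F_i\coloneqq E_i/E_{i+1}$ for $0\le i\le s$, and let $r_i$ be its rank. Write
\[
a_i\coloneqq\binom b{p_i}^{-1}h^0(Q_{p_i}\otimes F_i).
\]

Let $i<s$. By maximality of $E_{i+1}$, the subbundle $F_i\subset E/E_{i+1}$ has no non-zero $p_{i+1}$-positive subbundle. By Proposition \ref{dichotomy}, the bundle $F_i(-D)$ satisfies the hypothesis of Lemma \ref{few} with $p'=p_{i+2}$. We have
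\[
\frac{u(p_{i+2})}{u(p_i)}\le\Big(1+\frac2q\Big)\Big(1+\frac2{q-1}\Big),
\]
so $h^0(F_i)\le\big(1+O(1/q)\big)a_i+r_i\deg D$.

For $i=s$ we use \eqref{koszul} directly. The bundle $\Lambda^{p_s}M$ has rank $\frac1q\binom b{p_s}$, and $\Lambda^{p_s}M\otimes F_s$ is a subsheaf of a direct sum of copies of $E$. So the bound (a) of Section 2 gives $h^0(F_s)\le a_s+2gr/q$. Altogether
\begin{equation}\label{sum}
h^0(E)\le\big(1+O(1/q)\big)\sum_{i=0}^sa_i+O(rg/q).
\end{equation}

\textbf{Step 2.} We estimate the $a_i$ by Riemann--Roch. For $i\ge1$, the term $h^1(Q_{p_i}\otimes F_i)$ is bounded because $F_i$ is $p_i$-positive. For $i=0$, the bundle $F_0$ is a quotient of $E$. By Serre duality and the bound (a),
\[
h^1(Q_{p_0}\otimes F_0)\le h^1(Q_{p_0}\otimes E)\le2gr\rk Q_{p_0}=\frac{2gr}q\binom b{p_0}.
\]
As $g/n+b=O(g/q)$, it follows from \eqref{numerics} that
\begin{equation}\label{lines}
\sum_{i=0}^sa_i\le\sum_{i=0}^s\big(t_i\deg F_i-t_i^2\,r_i\,g\big)+O(rg/q).
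\end{equation}

\textbf{Step 3.} Semistability gives $\deg E_i\le\mu\rk E_i$. Since $t_0\le t_1\le\dots\le t_s$,
\[
\sum_{i=0}^st_i\deg F_i=t_0\deg E+\sum_{i=1}^s(t_i-t_{i-1})\deg E_i\le\mu\sum_{i=0}^st_ir_i .
\]
For every real $t$ we have $t\mu-t^2g\le\mu^2/4g$. So the sum on the right side of \eqref{lines} is at most $r\mu^2/4g$. As $\mu^2/4g\le g$, the inequality \eqref{sum} becomes
\[
\frac{h^0(E)}r\le\frac{\mu^2}{4g}+O\Big(\frac gq\Big).
\]
Choosing $q$ large in terms of $\varepsilon$ completes the proof.
\end{proof}

\subsection{Curves on K3 surfaces}

\begin{Prop}\label{sharp}
Let $0<t<1$ be a rational number. For every large $g$ there is a curve $C$ of genus $g$ with $\nu(C)=\lfloor(g+1)/2\rfloor$, and a semistable bundle $E$ on $C$ of slope $\mu=t(2g-2)$, such that
\[
\frac{h^0(C,E)}{\rk E}\ge\frac{\mu^2}{4g}-O_t(1).
\]
\end{Prop}

\begin{proof}
Write $t=c/r$. Let $(X,H)$ be a polarised K3 surface of genus $g\ge r^2$ with $\Pic(X)=\mathbb{Z}H$, and let $C\in|H|$ be very general. Then $\End(JC)=\mathbb{Z}$ by \cite{CG}, and $C$ has gonality $\lfloor(g+3)/2\rfloor$ by \cite{La1}. Lemma \ref{gonality} gives the value of $\nu(C)$.

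There is a slope stable Lazarsfeld--Mukai bundle $\mathcal{E}$ on $X$ with Mukai vector $(r,H,\lfloor g/r\rfloor)$ whose restriction to $C$ is semistable. It is the bundle which computes the rank $r$ Clifford index of $C$ in \cite[Theorem 1.1]{FL}. The tensor power $E\coloneqq\mathcal{E}^{\otimes c}|_C$ is semistable of slope $t(2g-2)$. Since $\mathcal{E}^{\otimes c}$ is slope semistable and $0<c<r$, we have $H^2(X,\mathcal{E}^{\otimes c})=0$ and $H^0(X,\mathcal{E}^{\otimes c}(-H))=0$. Hence $h^0(C,E)\ge\chi(X,\mathcal{E}^{\otimes c})$. By Riemann--Roch,
\[
\frac{\chi(X,\mathcal{E}^{\otimes c})}{r^c}=2+\frac cr\big(\lfloor g/r\rfloor-r\big)+\frac{c(c-1)}{r^2}(g-1)=t^2g+O_t(1).
\]
This proves the claim, as $\mu^2/4g=t^2g+O(1)$.
\end{proof}

\begin{thebibliography}{FKLR}

\bibitem[Ap]{Ap} M.~Aprodu, \emph{On the vanishing of higher syzygies of curves}, Math. Z. \textbf{241} (2002).

\bibitem[BGN]{BGN} L.~Brambila-Paz, I.~Grzegorczyk and P.~E.~Newstead, \emph{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. \textbf{6} (1997).

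\bibitem[CG]{CG} C.~Ciliberto and G.~van der Geer, \emph{On the Jacobian of a hyperplane section of a surface}, in: Classification of irregular varieties, Lecture Notes in Math. \textbf{1515}, Springer, 1992.

\bibitem[Fe1]{Fe1} S.~Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing}, J. Reine Angew. Math. \textbf{765} (2020).

\bibitem[Fe2]{Fe2} S.~Feyzbakhsh, \emph{Mukai's program (reconstructing a K3 surface from a curve) via wall-crossing, II}, arXiv preprint, June 2020.

\bibitem[FKLR]{FKLR} S.~Feyzbakhsh, N.~Koseki, Z.~Liu and N.~Rekuski, \emph{Stability conditions on Calabi--Yau threefolds via Brill--Noether theory of curves}, arXiv:2509.24990.

\bibitem[FL]{FL} S.~Feyzbakhsh and C.~Li, \emph{Higher rank Clifford indices of curves on a K3 surface}, Selecta Math. \textbf{27} (2021), arXiv:1810.10825.

\bibitem[FN]{FN} S.~Feyzbakhsh and A.~Novik, \emph{Derived category of coherent systems on curves and stability conditions}, arXiv:2511.01601.

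\bibitem[Gr]{Gr} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984).

\bibitem[Ha]{Ha} J.~Harris, with the collaboration of D.~Eisenbud, \emph{Curves in projective space}, Presses de l'Universit\'e de Montr\'eal, 1982.

\bibitem[KN]{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, in: Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. \textbf{732}, Springer, 1979.

\bibitem[Ki]{Ki} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem[La1]{La1} R.~Lazarsfeld, \emph{Brill--Noether--Petri without degenerations}, J. Differential Geom. \textbf{23} (1986).

\bibitem[La2]{La2} R.~Lazarsfeld, \emph{A sampling of vector bundle techniques in the study of linear series}, in: Lectures on Riemann surfaces (Trieste, 1987), World Scientific, 1989.

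\bibitem[Li]{Li} C.~Li, \emph{On stability conditions for the quintic threefold}, Invent. Math. \textbf{218} (2019).

\bibitem[Ma]{Ma} G.~A.~Margulis, \emph{Probabilistic characteristics of graphs with large connectivity}, Problemy Peredachi Informatsii \textbf{10} (1974).

\bibitem[Me]{Me} V.~Mercat, \emph{Clifford's theorem and higher rank vector bundles}, Internat. J. Math. \textbf{13} (2002).

\bibitem[Mu]{Mu} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces, I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Oxford University Press, 1987.

\bibitem[Ne]{Ne} P.~E.~Newstead, \emph{Higher rank Brill--Noether theory and coherent systems: open questions}, arXiv:2108.08169.

\bibitem[Re]{Re} R.~Re, \emph{Multiplication of sections and Clifford bounds for stable vector bundles on curves}, Comm. Algebra \textbf{26} (1998).

\bibitem[Si]{Si} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety, I}, Publ. Math. IH\'ES \textbf{79} (1994).

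\end{thebibliography}

\end{document}
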